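\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,enumitem}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\phi{{\varphi}}
\def\v{{\varepsilon}}
\def\t{\widetilde}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\pr{\noindent{\it Proof. }}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Inter}{Inter}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Intertwined functions and measures of zero entropy]
{On intertwined rational functions and invariant measures of zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ and $B$ be rational functions of degree at least two that are not both special, and let $\mu$ be a non-atomic $A$-invariant probability measure with zero entropy and positive Lyapunov exponent. We prove that if a locally defined holomorphic map takes $\mu$ to a measure that is not singular with respect to some $B$-invariant probability measure, then this map is algebraic, and its graph lies on a curve invariant under $(A^{\circ k},B^{\circ l})$ for some $k,l\geq 1$. Thus, one such measure determines a non-special function up to intertwining. In particular, $\mu$ can be $B$-invariant only if $A$ and $B$ share an iterate. For the excluded pair $z^2$, $z^3$, the last statement is the open case of Furstenberg's conjecture. We also show that Poincar\'e functions of non-special rational functions have no non-trivial decompositions with a transcendental left factor.
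\end{abstract}

\maketitle

\section{Introduction}
Rational functions $A$ and $B$ of degree at least two are called \emph{intertwined} if the endomorphism
\[
(A,B)\colon (z_1,z_2)\mapsto (A(z_1),B(z_2))
\]
of $(\C\P^1)^2$ has an irreducible periodic curve whose two projections are non-constant. Such curves were classified by Medvedev and Scanlon \cite{ms} for polynomials and by Pakovich \cite{ic} for rational functions. We write $\Inter(A)$ for the set of rational functions having an iterate intertwined with an iterate of $A$. For polynomials, the structure of this set was conjectured by Favre and Gauthier \cite{fg} and established by Pakovich \cite{int}. As usual, a function is called \emph{special} if it is a Latt\`es map or is conjugate to $z^{\pm d}$ or $\pm T_d$.

In applications, intertwining is typically deduced from an analytic coincidence. Levin and Przytycki \cite{lp} deduced it from the equality of the measures of maximal entropy, and Inou \cite{in} from an analytic conjugacy between polynomial-like restrictions. Extending the work of Dujardin, Favre, and Gauthier \cite{dfg}, Ji and Xie \cite[Theorem~1.7]{jx} proved that non-special $A$ and $B$ are intertwined, up to iteration, whenever some local biholomorphism $\sigma$ satisfies two conditions. First, $\sigma$ identifies open pieces of the Julia sets and, if these sets are smooth, also the measures of maximal entropy up to a factor. Second, $\sigma$ takes a non-atomic ergodic measure of $A$ with positive Lyapunov exponent to a measure equivalent to such a measure of $B$.

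It is natural to ask whether an invariant measure \emph{alone} can detect intertwining, with no assumption on the Julia sets. For $A=z^2$, $B=z^3$, and $\sigma=\id$, this leads to Furstenberg's conjecture, originating in \cite{fu}, that the Lebesgue measure on the unit circle is the only non-atomic probability measure invariant under both maps. Rudolph \cite{ru} and Johnson \cite{jo} settled the case of positive entropy, so what remains is to exclude measures of entropy zero. The same division appears for nonlinear maps. Hochman \cite{h1}, \cite{h2} proved rigidity theorems for smooth images of $z^d$-invariant measures of positive entropy, leaving open the case of measures of entropy zero. For recent work on the circle, see also \cite{h3} and \cite{circ}.

In this paper, we answer the question in the case of zero entropy and positive exponent, for all pairs of rational functions that are not both special. Let $\mathcal Z(A)$ be the set of non-atomic $A$-invariant Borel probability measures $\mu$ on $\C\P^1$ such that $h_\mu(A)=0$ and the Lyapunov exponent
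\[
\chi(x)=\lim_{n\to\infty}\frac1n\log\|(A^{\circ n})'(x)\|
\]
is positive for $\mu$-almost every $x$. Here the norm is spherical, and ergodicity is not assumed. The set $\mathcal Z(A)$ is always uncountable: some iterate of $A$ acts as the full shift on an expanding Cantor set, and every non-atomic measure of zero entropy for the shift, for instance a Sturmian measure, yields an element of $\mathcal Z(A)$ after averaging. If $A$ is hyperbolic, the condition on $\chi$ holds automatically.

Our main result is the following theorem.

\begin{theorem}\label{t1}
Let $A$ and $B$ be rational functions of degree at least two that are not both special, $\mu\in\mathcal Z(A)$, and $\nu$ an arbitrary $B$-invariant probability measure. Let $\sigma\colon U\to\C\P^1$ be a non-constant holomorphic map on a domain $U\subset\C\P^1$ such that $\sigma_*(\mu|_U)$ and $\nu$ are not mutually singular. Then the graph of $\sigma$ is contained in an irreducible algebraic curve invariant under $(A^{\circ k},B^{\circ l})$ for some $k,l\geq1$.
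\end{theorem}

Note that $\mu$ is carried by a set of Hausdorff dimension zero, and that the hypothesis concerns only an arbitrarily small part of its mass. The assumptions on the entropy, on the exponent, and on the pair $A,B$ are all needed (see Examples~\ref{ex1}--\ref{ex3}).

For $\sigma=\id$, we obtain the following statement.

\begin{corollary}\label{c1}
Let $A$ and $B$ be rational functions of degree at least two that are not both special and do not share an iterate. Then every measure in $\mathcal Z(A)$ is singular with respect to every $B$-invariant probability measure.
\end{corollary}

For example, if $0<|c|<1$, then the maps
\be\label{bl}
z^2\qquad\text{and}\qquad z^2\,\frac{z-c}{1-\bar cz}
\ee
of the unit circle have no common non-atomic invariant probability measure with zero entropy for $z^2$. The same assertion for $c=0$ is equivalent to Furstenberg's conjecture.

Theorem~\ref{t1} also yields an ergodic description of $\Inter(A)$.

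\begin{corollary}\label{c2}
Let $A$ be a non-special rational function of degree at least two, and let $\mu$ be any measure in $\mathcal Z(A)$. Then a rational function $B$ of degree at least two belongs to $\Inter(A)$ if and only if the image of $\mu$ under some non-constant holomorphic map, defined on a domain, is not singular with respect to some $B$-invariant probability measure.
\end{corollary}

In particular, if $A$ is a polynomial, then by \cite[Theorem~1.1]{int} the polynomials $B$ with this property are obtained from a finite list, of length bounded in terms of $\deg A$, by iteration, composition with symmetries of Julia sets, and conjugation.

Along the way, we prove a result about functional decompositions. Recall that a \emph{Poincar\'e function} of $A$ is a function $P$, meromorphic on $\C$ and injective near zero, such that $P(\lambda t)=A^{\circ a}(P(t))$ for some $a\geq1$ and $|\lambda|>1$. Such a function has infinitely many rational left factors. It turns out that, for non-special $A$, it has no other non-trivial left factors.

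\begin{theorem}\label{t2}
Let $P$ be a Poincar\'e function of a non-special rational function. If $P=p\circ h$, where $p$ is a transcendental meromorphic function and $h$ is an entire function, then $h$ is a polynomial of degree one.
\end{theorem}

We do not consider measures of positive entropy. Nor does our method say anything about the pair $z^2$, $z^3$, since it relies on nonlinearity.

The paper is organized as follows. In Section~2, we recall the theorems of Levin and of Ji and Xie, and attach a linearizing coordinate to almost every point of a measure $\mu\in\mathcal Z(A)$. In Section~3, which contains the main new argument, we show that every local symmetry of $\mu$ is linear in these coordinates. For this, we compose the symmetry with iterates of $A$ at random. Zero entropy confines the jets of the compositions to a small set, while a nonlinear term would allow one to read off the random choices from the jets. In Section~4, we study curves whose iterated preimages have components of genus at most one, and prove Theorem~\ref{t2} for a wider class of functions. In Section~5, we combine these results to prove Theorem~\ref{t1} and its corollaries.

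\section{Invariant measures}
\subsection{Measures of maximal entropy}
Throughout, $A$ and $B$ are rational functions of degrees $d_A,d_B\geq2$, and $D(x,r)$ is a Euclidean disc. We denote by $J(A)$ the Julia set of $A$ and by $\omega_A$ its measure of maximal entropy. This measure has support $J(A)$, has continuous local potentials, and satisfies $A^*\omega_A=d_A\omega_A$. Hence, the pullback $f^*\omega_A$ is defined for every holomorphic map $f$ and depends continuously on $f$. If $f$ is meromorphic on $\C$, then by Picard's theorem $f^*\omega_A=0$ only for constant $f$.

If $A$ is special, then there is a meromorphic function $\Theta_A$ on $\C$ such that $A\circ\Theta_A=\Theta_A\circ L$ for an affine map $L$. This function has finitely many critical or omitted values, and it is a Galois covering of its image with affine deck transformations (see \cite{mi}).

For non-special functions, we use the following two results. The first is due to Levin \cite{le} (for this formulation, see \cite[Theorem~3.1]{jx}).

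\begin{theorem}\label{lev}
Let $A$ be non-special, and let $V$ be a domain meeting $J(A)$. If injective holomorphic maps $\sigma_n\colon V\to\C\P^1$ converge to the identity and satisfy $\sigma_n^*\omega_A=\omega_A|_V$, then $\sigma_n=\id$ for all large $n$.
\end{theorem}

The second is the case of \cite[Theorem~1.7]{jx} in which both measures are measures of maximal entropy.

\begin{theorem}\label{jxt}
Let $A$ be non-special, $V$ a disc meeting $J(A)$, and $\sigma\colon V\to\C\P^1$ an injective holomorphic map such that $\sigma^*\omega_B=c\,\omega_A|_V$ for some $c>0$. Then the graph of $\sigma$ lies on an irreducible algebraic curve that is preperiodic under $(A^{\circ a},B^{\circ b})$ for some $a,b\geq1$.
\end{theorem}

Theorem~\ref{lev} has the following consequence.

\begin{lemma}\label{tr}
Let $A$ be non-special, and let $P$ be a non-constant meromorphic function on $\C$ such that $P(\lambda t)=A^{\circ a}(P(t))$, where $|\lambda|>1$. Then $P^*\omega_A$ is not invariant under any non-trivial translation. In particular, $P$ is not periodic.
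\end{lemma}

\pr The map $t\mapsto\lambda t$ multiplies $P^*\omega_A$ by a constant. Thus, invariance under the translation by $\tau\neq0$ implies invariance under the translations by $\tau\lambda^{-j}$, $j\geq1$. If $\phi$ is a branch of $P^{-1}$ near a point of $J(A)$, then the maps $P(\phi+\tau\lambda^{-j})$ contradict Theorem~\ref{lev}. \qed

\subsection{Measures of zero entropy}
Let $\mu\in\mathcal Z(A)$, where $A$ may be special. The two lemmas below are standard (see \cite{ma}, \cite{do}, \cite[Chapter~11]{pu}, \cite{lm}). Since they are usually stated for ergodic measures, we recall the arguments.

Let $\Delta(z)$ be the spherical distance from $z$ to the critical set of $A$. The function $\log\|A'\|$ is bounded above and has integral $\int\chi\,d\mu>0$. Therefore, both $\log\|A'\|$ and $\log\Delta$ are $\mu$-integrable.

\begin{lemma}\label{dim}
For $\mu$-almost every $x$, we have $\mu(D(x,r))=r^{o(1)}$ as $r\to0$. In particular, $\mu$ is carried by a set of Hausdorff dimension zero.
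\end{lemma}

\pr For every $\eta>0$, there is $\v>0$ such that
\[
\dist(A(z),A(z'))\geq e^{-\eta}\|A'(z)\|\dist(z,z')
\]
whenever $\dist(z,z')\leq\v\Delta(z)$. Cut each of the sets $\{2^{-i}<\Delta\leq2^{1-i}\}$ into a bounded number of pieces of diameter at most $\v2^{-i}$. Since $\log\Delta$ is integrable, the resulting partition $\mathcal P$ has finite entropy. As $h_\mu(A)=0$, the Shannon--McMillan--Breiman theorem shows that, for almost every $x$, the element of $\bigvee_{i<n}(A^{\circ i})^{-1}\mathcal P$ containing $x$ has measure $e^{-o(n)}$. On the other hand, its diameter is at most $e^{-(\chi(x)-\eta)n+o(n)}$. This proves the lemma on the set $\{\chi>\eta\}$, and $\eta$ is arbitrary. \qed

\smallskip

A transformation of zero entropy is invertible almost everywhere (see \cite[Chapter~4]{wa}). Thus, there is a Borel set $X\subset\C$ of full measure, containing no critical points, on which $A$ is a bijection and $\chi$ is defined and positive.

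\begin{lemma}\label{coord}
After removing an invariant null set from $X$, one can associate with each $x\in X$, in a measurable way, a holomorphic germ $\psi_x$ at $x$ such that
\[
\psi_x(x)=0,\qquad\psi_x'(x)=1,\qquad\psi_{A(x)}\circ A=A'(x)\,\psi_x.
\]
\end{lemma}

\pr Let $x_{-n}$ be the backward orbit of $x$ in $X$. By the ergodic theorem, for almost every $x$ we have
\[
\|(A^{\circ n})'(x_{-n})\|=e^{n\chi(x)+o(n)},\qquad\Delta(x_{-n})=e^{-o(n)}.
\]
Moreover, the branches $\phi_n$ of $(A^{\circ n})^{-1}$ with $\phi_n(x)=x_{-n}$ are all defined on one disc $V$ about $x$, and the diameters of $\phi_n(V)$ decrease exponentially (apply \cite[Section~11.2]{pu} to the ergodic components of $\mu$). Hence, the distortion of $A$ on $\phi_n(V)$ is exponentially small. It follows that, if $\iota_n$ is a rotation of the sphere taking $x_{-n}$ to zero, then the limit
\[
\psi_x=\lim_{n\to\infty}\frac{\iota_n\circ\phi_n}{(\iota_n\circ\phi_n)'(x)}
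\]
exists on $V$. The required identities follow from this formula. \qed

\section{Local symmetries of measures of zero entropy}
Let $h$ be an injective holomorphic germ at a point $x\in X$ with $h(x)\in X$. We say that $h$ is \emph{linear at $x$} if
\[
\psi_{h(x)}\circ h=h'(x)\,\psi_x.
\]
Thus, $A$ is linear at every point of $X$. In this section, we prove the following result.

\begin{theorem}\label{lin}
Let $A$ be a rational function of degree at least two, and $\mu\in\mathcal Z(A)$. Let $\gamma\colon V\to\C$ be an injective holomorphic function on a domain $V\subset\C$, and $E\subset V$ a Borel set such that $\gamma_*(\mu|_E)$ is absolutely continuous with respect to $\mu$. Then $\gamma$ is linear at $\mu$-almost every point of $E$.
\end{theorem}

\subsection{Random compositions}
Let $q\geq2$ be an integer. If a germ $h$ as above satisfies
\be\label{defb}
h'(x)\,\psi_x=g+b\,g^q+O(g^{q+1}),\qquad\text{where}\quad g=\psi_{h(x)}\circ h,
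\ee
we write $b=b(h,x)$. Germs of this form are closed under composition and inversion, and substitution gives
\be\label{coc}
b(h_2\circ h_1,x)=b(h_2,h_1(x))+h_2'(h_1(x))^{1-q}\,b(h_1,x).
\ee

Assume that Theorem~\ref{lin} is false. Then, for some $q\geq2$, which we now fix, $b(\gamma,x)$ is defined and non-zero on a subset of $E$ of positive measure. In particular, $\gamma\neq\id$. Since $\mu$ has no atoms, we can shrink $V$ and $E$, keeping $\mu(E)>0$, so that $E$ is compact and $V\cap\gamma(V)=\emptyset$. We extend $\gamma$ to an involution of $V\cup\gamma(V)$, and set
\[
K=E\cup\gamma(E).
\]
Shrinking $E$ further, we may assume that $K\subset X$ and that, for some constants $C_0>1$ and $\chi_0>0$, the following conditions hold:
\begin{enumerate}[label=\upshape(\alph*)]
\item $C_0^{-1}\leq|b(\gamma,x)|\leq C_0$ and $\chi(x)\geq\chi_0$ for all $x\in K$;
\item $\psi_x$ is holomorphic and injective on $D(x,C_0^{-1})$ for all $x\in K$;
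\item $\gamma_*(\mu|_E)=\varrho\,\mu$, where $0<\varrho\leq C_0$ on $\gamma(E)$.
\end{enumerate}
By (b), each Taylor coefficient of $\psi_x$ is bounded on $K$. Replacing $\mu$ by its normalized restriction to the invariant set $\{\chi\geq\chi_0\}$, we may also assume that $\chi\geq\chi_0$ on all of $X$.

To make $\gamma$ measure preserving, we add a variable, as in Maharam's construction. Let $Y=X\times(0,1)$, and let $\mathbf m$ be the product of $\mu$ and the Lebesgue measure. By (c), the map
\[
(x,s)\mapsto\bigl(\gamma(x),\,s\varrho(\gamma(x))\bigr)
\]
sends $E\times(0,C_0^{-1})$ onto a disjoint subset of $Y$ and preserves $\mathbf m$. Let $W$ be the union of these two sets, and let $S$ be the involution of $Y$ that interchanges them by this map and fixes all other points. Set
\[
T=A\times\id,\qquad\theta=\mathbf m(W)>0.
\]
Both $S$ and $T$ are measure preserving bijections of $Y$.

Let $N$ and $\ell$ be positive integers, to be chosen later. Take a random point $y_0\in Y$ with law $\mathbf m$ and, independently of it, independent integers $j_i$, $i\in\Z$, uniformly distributed in $\{\ell,2\ell,\dots,N\ell\}$. Define $y_i$, $i\in\Z$, by
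\[
y_i=S\circ T^{\circ j_i}(y_{i-1}),
\]
and let $x_i$ be the first coordinate of $y_i$. The process $(y_i,j_i)$ is stationary, and each $y_n$ has law $\mathbf m$ and is independent of the whole sequence $(j_i)$. Further, set
\[
h_i=\begin{cases}\gamma\circ A^{\circ j_i}&\text{if }y_i\in W,\\ A^{\circ j_i}&\text{if }y_i\notin W,\end{cases}
\qquad\qquad w_n=h_n\circ\dots\circ h_1.
\]
Then $h_i(x_{i-1})=x_i$ and $w_n(x_0)=x_n$. We study the jets
\[
v_n=\Bigl(w_n'(x_0),\ \frac{w_n''(x_0)}{2!},\ \dots,\ \frac{w_n^{(q)}(x_0)}{q!}\Bigr)\in\C^q.
\]

Each $h_i$ is defined and uniformly Lipschitz on a spherical disc of fixed radius about $x_{i-1}$. Hence, there is $L=L(N,\ell)$ such that, if $y_0,y_n\in W$, then $w_n$ maps $D(x_0,2e^{-Ln})$ holomorphically into $D(x_n,1)$. By the Cauchy estimates, in this case
\be\label{cau}
|w_n^{(s)}|\leq e^{O(n)}\quad\text{on } D(x_0,e^{-Ln}),\qquad1\leq s\leq q+1.
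\ee
Here and below, the constants in $O(n)$ may depend on $N$ and $\ell$, but not on the parameters $\kappa$ and $\kappa'$ introduced later.

\subsection{Concentration of jets}
The essential point of the next lemma is that the constant $c$ does not depend on $N$.

\begin{lemma}\label{conc}
There exist a constant $c=c(q)$ and sets $\mathcal F_n\subset\C^q$ with $|\mathcal F_n|\leq e^{cn}$ such that the following holds for all $N$, $\ell$, and $\kappa>0$. Almost surely on the event $y_0\in W$, there are infinitely many $n$ for which
\[
y_n\in W\qquad\text{and}\qquad\dist(v_n,\mathcal F_n)\leq e^{-\kappa n}.
\]
\end{lemma}

\pr Set $M=6q+19$. For a given $n$, call a disc \emph{heavy} if its $\mu$-measure is at least $e^{-Mn}$. Since $\mu$ has no atoms, the radii of heavy discs are bounded away from zero. Choose pairwise disjoint heavy discs one after another, each of radius less than twice the infimum of the radii still available. The process stops after at most $e^{Mn}$ steps. Let $\Sigma_n$ be the set of centers of the chosen discs. Every heavy disc $D(z,r)$ meets a chosen disc of radius less than $2r$, so
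\be\label{net}
\dist(z,\Sigma_n)\leq3r.
\ee
We define $\mathcal F_n$ as the set of vectors of divided differences
\be\label{dd}
\Biggl(\ \sum_{i=0}^s\frac{\eta_i}{\prod_{0\leq i'\leq s,\,i'\neq i}(\xi_i-\xi_{i'})}\Biggr)_{1\leq s\leq q},
\ee
where $\xi_0,\dots,\xi_q\in\Sigma_n$ are distinct and $\eta_0,\dots,\eta_q\in\Sigma_n$. Thus, we can take $c=2(q+1)M$.

Let $\delta_n=e^{-\kappa'n}$, where $\kappa'>L$ is a large constant. For a fixed sequence $(j_i)$, cut the set of initial points $y_0\in W$ into at most $2^n$ \emph{classes} according to which of the points $y_1,\dots,y_n$ belong to $W$. For a class $Z$, let $\mu_Z$ be the projection of $\mathbf m|_Z$ to $\C$. The composition $w_n$ is the same for all points of $Z$, and the map $y_0\mapsto y_n$ preserves $\mathbf m$. Therefore,
\be\label{push}
(w_n)_*\mu_Z\leq\mu.
\ee
Call $z\in\C$ a \emph{node} of $Z$ if there is $r=r(z)>0$ such that
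\be\label{node}
\mu(D(z,\delta_n))\geq e^{-n},\qquad\mu(D(z,5r))\leq e^{-3n},\qquad\mu_Z(D(z,r^{q+1}))\geq e^{-Mn}.
\ee
Notice that the first two inequalities imply $5r<\delta_n$.

We first show that, almost surely on the event $y_0\in W$, there are infinitely many $n$ such that $y_n\in W$ and $x_0$ is a node of the class of $y_0$. By Lemma~\ref{dim}, the first inequality in \eqref{node} holds at $x_0$ for all large $n$. Further, the function
\[
\phi(r)=-\log\mu(D(x_0,r))
\]
tends to infinity and is $o(\log(1/r))$ as $r\to0$. Hence, there are arbitrarily small $r$ with
\[
\phi(r^{q+1})\leq(q+3)\,\phi(5r).
\]
Indeed, otherwise $\phi(s^{q+2})\geq(q+3)\phi(s)$ for all small $s$, and iterating this inequality contradicts $\phi(r)=o(\log(1/r))$. By the ergodic theorem, the set of $n$ with $y_n\in W$ has a positive density. So, if $r$ as above is small enough, this set contains an integer $n$ between $\phi(5r)/6$ and $\phi(5r)/3$. For this $n$,
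\be\label{rad}
\mu(D(x_0,5r))\leq e^{-3n},\qquad\mu(D(x_0,r^{q+1}))\geq e^{-(M-1)n}.
\ee
It remains to replace $\mu$ by $\mu_Z$ in the last inequality. By the Besicovitch covering theorem, the set of $z$ such that
\[
\mu_Z(D(z,s))<e^{-n}\mu(D(z,s))\quad\text{for some } s\leq1
\]
has $\mu_Z$-measure at most $Ce^{-n}$, where $C$ is an absolute constant. The sum over all classes is at most $C(2/e)^n$. By the Borel--Cantelli lemma, $x_0$ lies outside the set corresponding to the class of $y_0$ for all large $n$. Thus, \eqref{rad} yields \eqref{node}.

Next, we show that there are many nodes near $x_0$. The points satisfying the first inequality in \eqref{node} are covered by at most $e^n$ discs $Q$ of radius $2\delta_n$. Call a pair $(Z,Q)$ \emph{poor} if $Q$ does not contain $q+1$ nodes $z$ of $Z$ with pairwise disjoint discs $D(z,r(z))$. For such a pair, by the Vitali covering lemma, the nodes of $Z$ in $Q$ are covered by at most $q$ discs $D(z,5r(z))$. Therefore, the nodes belonging to poor pairs lie in a set of $\mu$-measure at most
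\[
2^n\cdot e^n\cdot qe^{-3n}.
\]
Applying the Borel--Cantelli lemma again, we conclude that, almost surely on the event $y_0\in W$, there are infinitely many $n$ with the following property: $y_n\in W$, and the class of $y_0$ has nodes $z_0,\dots,z_q\in D(x_0,4\delta_n)$ with pairwise disjoint discs $D(z_i,r_i)$, where $r_i=r(z_i)$.

Fix such an $n$, sufficiently large. The discs $D(z_i,r_i^{q+1})$ are heavy. By \eqref{cau} and \eqref{push}, their images under $w_n$ lie in heavy discs of radii $e^{O(n)}r_i^{q+1}$. Thus, \eqref{net} provides $\xi_i,\eta_i\in\Sigma_n$ such that
\[
|\xi_i-z_i|\leq3r_i^{q+1},\qquad|\eta_i-w_n(\xi_i)|\leq e^{O(n)}r_i^{q+1}.
\]
Since $|z_i-z_{i'}|\geq r_i+r_{i'}$, we have $|\xi_i-\xi_{i'}|\geq r_i/2$ for $i'\neq i$. Consequently, replacing $\eta_i$ by $w_n(\xi_i)$ changes the vector \eqref{dd} by at most
\[
e^{O(n)}\max_i r_i\leq e^{O(n)}\delta_n.
\]
The resulting vector consists of divided differences of $w_n$ at points of $D(x_0,5\delta_n)$. By \eqref{cau}, it differs from $v_n$ by at most $e^{O(n)}\delta_n$. Taking $\kappa'$ large enough, we obtain the lemma. \qed

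\subsection{Separation of jets}
We now show that $y_n$ and an approximate value of $v_n$ determine a definite proportion of the numbers $j_1,\dots,j_n$, once the others are known.

\begin{lemma}\label{sep}
For every $N$, there exist $\ell$, $\kappa>0$, and events $\mathcal E_n$ with the following properties:
\begin{enumerate}[label=\upshape(\roman*)]
\item with positive probability, $y_0\in W$ and $\mathcal E_n$ occurs for all large $n$ such that $y_n\in W$;
\item for all large $n$ and all $v\in\C^q$,
\[
\Prob\bigl(\mathcal E_n\text{ and }|v_n-v|\leq e^{-\kappa n}\bigr)\leq2^nN^{-\theta n/4}.
\]
\end{enumerate}
\end{lemma}

\pr In this proof, $C$ denotes various constants independent of $N$, $\ell$, and $n$. Set
\[
a_i=h_i'(x_{i-1}),\qquad\alpha_i=\|h_i'(x_{i-1})\|,\qquad\v_i=|\log\alpha_i-j_i\chi(x_{i-1})|.
\]
Call an index $i$ \emph{good} if $y_{i-1}\in W$ and
\[
\v_i+\v_{i-1}+\dots+\v_{i-s}\leq(s+1)\chi_0\ell/4\qquad\text{for all } s\geq0.
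\]
For a good index $i$, we have
\be\label{good}
\v_i\leq\chi_0\ell/4,\qquad\alpha_{i-1}\cdots\alpha_{i-s}\geq e^{s\chi_0\ell/2},\quad s\geq1.
\ee
By the ergodic theorem in $L^1$, the expectation of $\v_i$ is $o(\ell)$ as $\ell\to\infty$ with $N$ fixed. So, by the maximal ergodic inequality, for large $\ell$ each index is good with probability at least $\theta/2$.

Let $\mathcal E_n$ be the event that $y_0,y_n\in W$, $|w_n'(x_0)|\geq1$, and at least $\theta n/4$ of the indices $2,\dots,n$ are good. The density of good indices exceeds $\theta/4$ on a shift-invariant event of positive probability. Since some $y_i$ lies in $W$ on this event, its intersection with $\{y_0\in W\}$ also has positive probability. Moreover, on this event the ergodic average of $\log\alpha_i$ is positive by \eqref{good}. As the Euclidean and spherical metrics are comparable on $K$, this proves (i).

To prove (ii), set $b_i=b(h_i,x_{i-1})$ and $\beta_i=b(w_i,x_0)$. By \eqref{coc},
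\be\label{rec}
\beta_0=0,\qquad\beta_i=b_i+a_i^{1-q}\beta_{i-1}.
\ee
Notice that $b_i$ depends only on $y_i$: it equals $b(\gamma,\gamma(x_i))$ if $y_i\in W$, and zero otherwise. Suppose that $y_0\in W$ and that $i\geq2$ is good. Expanding \eqref{rec} and using \eqref{good}, together with the fact that $x_s\in K$ whenever $b_s\neq0$, we obtain
\be\label{small}
|\beta_{i-1}-b_{i-1}|\leq Ce^{-\chi_0\ell/2},\qquad|w_{i-1}'(x_0)|^{1-q}\leq Ce^{-\chi_0\ell/2}.
\ee
In particular, for large $\ell$,
\be\label{size}
(2C_0)^{-1}\leq|\beta_{i-1}|\leq2C_0.
\ee

Consider now two realizations of the process that belong to the event in (ii) and have the same point $y_n$. We mark the quantities related to the second one with a tilde. Let $a=w_n'(x_0)$, and let $g_q$ be the $q$th Taylor coefficient of $\psi_{x_n}\circ w_n$ at $x_0$. Comparing the $q$th Taylor coefficients in \eqref{defb}, we see that
\[
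|\beta_n+g_qa^{-q}|\leq C|a|^{1-q}.
\]
The number $g_q$ is a polynomial in the coordinates of $v_n$ whose coefficients are bounded and depend only on $x_n$. Since $|v_n-\t v_n|\leq2e^{-\kappa n}$ and $|a|,|\t a|\geq1$, it follows from \eqref{cau} that
\[
|g_qa^{-q}-\t g_q\t a^{-q}|\leq e^{O(n)-\kappa n}.
\]
We choose $\kappa$, depending on $N$ and $\ell$, so large that the right-hand side is at most $|a|^{1-q}$ and $|\t a|\geq|a|/2$. Then
\be\label{close}
|\beta_n-\t\beta_n|\leq C|a_1\cdots a_n|^{1-q}.
\ee

We claim that if $i\in\{2,\dots,n\}$ is good for both realizations and $j_s=\t j_s$ for $i<s\leq n$, then $j_i=\t j_i$. Indeed, in this case $y_s=\t y_s$ and $b_s=\t b_s$ for $i\leq s\leq n$, while $a_s=\t a_s$ for $i<s\leq n$. Hence, \eqref{rec} gives
\[
\beta_n-\t\beta_n=(a_{i+1}\cdots a_n)^{1-q}\bigl(a_i^{1-q}\beta_{i-1}-\t a_i^{1-q}\t\beta_{i-1}\bigr).
\]
Combined with \eqref{close} and \eqref{small}, this yields
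\[
\bigl|\beta_{i-1}-(a_i/\t a_i)^{q-1}\t\beta_{i-1}\bigr|\leq C|w_{i-1}'(x_0)|^{1-q}\leq Ce^{-\chi_0\ell/2}.
\]
By \eqref{size}, for large $\ell$ we conclude that $C^{-1}\leq|a_i/\t a_i|\leq C$. Since $x_i=\t x_i$ and $x_{i-1},\t x_{i-1}\in K$, it follows that
\[
|\log\alpha_i-\log\t\alpha_i|\leq C.
\]
On the other hand, $y_{i-1}$ and $\t y_{i-1}$ both lie on the $T$-orbit of $S(y_i)$, so $\chi(x_{i-1})=\chi(\t x_{i-1})$. If $j_i\neq\t j_i$, then \eqref{good} implies
\[
|\log\alpha_i-\log\t\alpha_i|\geq\chi_0\ell/2.
\]
For large $\ell$, this is a contradiction, and the claim is proved.

Fix $y_n$ and a set $I\subset\{2,\dots,n\}$ with $|I|\geq\theta n/4$. By the claim and descending induction, among the realizations in the event in (ii) for which all indices in $I$ are good, the sequence $j_1,\dots,j_n$ is determined by its terms with indices outside $I$. There are at most $2^n$ choices of $I$. Thus, for a given $y_n$, at most $2^nN^{n-\theta n/4}$ sequences occur. Since $(j_1,\dots,j_n)$ is uniformly distributed and independent of $y_n$, this proves (ii). \qed

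\vskip 0.2cm
\noindent{\it Proof of Theorem~\ref{lin}.}
Let $c$ and $\mathcal F_n$ be as in Lemma~\ref{conc}. Choose $N$ such that
\[
2e^cN^{-\theta/4}<1,
\]
and then choose $\ell$, $\kappa$, and $\mathcal E_n$ as in Lemma~\ref{sep}. By (ii), the events
\[
\mathcal E_n\cap\{\dist(v_n,\mathcal F_n)\leq e^{-\kappa n}\}
\]
have summable probabilities, so almost surely only finitely many of them occur. By (i) and Lemma~\ref{conc}, infinitely many of them occur with positive probability. This contradiction proves the theorem. \qed

\section{Generalized Poincar\'e functions}
\subsection{Preimages of genus zero or one}
When $C$ is the diagonal, the next theorem is closely related to Pakovich's theorem on intersections of orbits \cite{orb}, whose proof uses heights and the results of \cite{gen}. We need it for arbitrary curves, and give an analytic proof. The rescaling at a repelling point used below goes back to \cite{le}.

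\begin{theorem}\label{gen}
Let $A$ be non-special, and let $C\subset(\C\P^1)^2$ be an irreducible algebraic curve with non-constant projections. Suppose that, for all $n,m\geq0$, the preimage of $C$ under $(A^{\circ n},B^{\circ m})$ has a component of geometric genus at most one. Then $C$ is invariant under $(A^{\circ a},B^{\circ b})$ for some $a,b\geq1$ with $d_A^a=d_B^b$.
\end{theorem}

\pr Let $\pi_1,\pi_2$ be the projections from the normalization of $C$, and let $c$ be the ratio $\deg\pi_1/\deg\pi_2$. Then $\pi_1^*\omega_A-c\,\pi_2^*\omega_B=dd^cH$ for a continuous function $H$. Thus, if $f$ and $g$ are non-constant holomorphic maps on a domain such that $(A^{\circ n}\circ f,B^{\circ m}\circ g)$ takes values in $C$, then
\be\label{pot}
d_A^n\,f^*\omega_A-c\,d_B^m\,g^*\omega_B=dd^c\t H,\qquad\text{where}\quad|\t H|\leq\max|H|.
\ee

For each $n$, choose $m=m(n)$ with $1\leq d_A^n/d_B^m<d_B$, and parametrize a component of genus at most one of the corresponding preimage by rational or elliptic functions $f_n,g_n$. The spherical derivative of $(f_n,g_n)$ attains its maximum on $\C$. After an affine change of variable, this maximum equals one and is attained at zero. So, along a subsequence, $(f_n,g_n)$ converges to a non-constant map $(f,g)$, and \eqref{pot} gives
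\be\label{prop}
f^*\omega_A=c_1\,g^*\omega_B
\ee
for some $c_1>0$. In particular, both $f$ and $g$ are non-constant. By Theorem~\ref{jxt}, applied to a branch of $g\circ f^{-1}$, the image of $(f,g)$ lies on a curve $Z$ preperiodic under some $(A^{\circ a},B^{\circ b})$. We compose $(f_n,g_n)$ and $(f,g)$ with a fixed iterate of this endomorphism, which decreases $n$ and $m$ by constants, and replace $(a,b)$ by a multiple. In this way, we may assume that $Z$ is invariant.

The induced endomorphism of the normalization of $Z$ has degree $d=d_A^a=d_B^b$. Its Julia set is perfect, repelling periodic points are dense in it, and it meets the image of the lift of $(f,g)$. Hence, there is a point $t_0$, near which both $f$ and $g$ are injective, that is mapped to a repelling periodic point. Replacing $(a,b)$ by a multiple again, we assume that this point is fixed. Let $\lambda$ be its multiplier, and let $(P,Q)\colon\C\to Z$ be its linearizing map. Then $P$ and $Q$ are injective near zero, and
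\[
P(\lambda t)=A^{\circ a}(P(t)),\qquad Q(\lambda t)=B^{\circ b}(Q(t)).
\]
Set $\omega=P^*\omega_A$. By \eqref{prop}, the measure $Q^*\omega_B$ is proportional to $\omega$ near zero, and hence everywhere.

Since $n/a-m/b$ is bounded, after passing to a subsequence we can write $n=aj+n_0$ and $m=bj+m_0$, where $j\to\infty$ and $n_0,m_0\geq0$ are fixed. The maps
\[
\zeta_j=Q^{-1}\circ g_n\circ f_n^{-1}\circ P
\]
converge to the identity on a neighborhood of zero, and on this neighborhood
\be\label{onc}
\bigl(A^{\circ n_0}(P(\lambda^jt)),\ B^{\circ m_0}(Q(\lambda^j\zeta_j(t)))\bigr)\in C.
\ee
By \eqref{pot}, there is a constant $c_2$ such that $\omega-c_2\zeta_j^*\omega$ has a potential of size $O(d^{-j})$. Letting $j\to\infty$, we see that $c_2=1$. Therefore, for the maps
\[
\zeta_{j,i}(t)=\lambda^i\zeta_j(\lambda^{-i}t),
\]
the measure $\omega-\zeta_{j,i}^*\omega$ has a potential of size $O(d^{i-j})$. Notice also that if $i,j\to\infty$ and $\lambda^i\zeta_j(0)\to\tau$, then $\zeta_{j,i}(t)\to t+\tau$ locally uniformly on $\C$.

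Suppose that the sequence $\lambda^j\zeta_j(0)$ is unbounded. Along a subsequence on which it tends to infinity, choose $i$ so that $1\leq|\lambda^i\zeta_j(0)|<|\lambda|$. Then $i\to\infty$ and $j-i\to\infty$. Passing to the limit, we find that $\omega$ is invariant under a non-trivial translation, contrary to Lemma~\ref{tr}. Thus, we may assume that $\lambda^j\zeta_j(0)\to\tau\in\C$. Taking $i=j$, we deduce from \eqref{onc} that
\be\label{tau}
\bigl(A^{\circ n_0}(P(t)),\ B^{\circ m_0}(Q(t+\tau))\bigr)\in C,\qquad t\in\C.
\ee
If $\tau=0$, then $C$ is the image of $Z$ under $(A^{\circ n_0},B^{\circ m_0})$, and the theorem follows.

Assume that $\tau\neq0$. Since $P$ and $Q$ are algebraically dependent, \eqref{tau} implies that
\[
R(P(t),P(t+\tau))=0
\]
for some non-zero polynomial $R$. Let $r$ be its degree in the second variable. As $P$ is transcendental, there are $r+1$ distinct branches $\phi_0,\dots,\phi_r$ of $P^{-1}$ on some disc centered at a point $z_0\in J(A)$. For every $j$, the functions $P(\lambda^j\phi_s(z)+\tau)$, $0\leq s\leq r$, are roots of the polynomial $R(A^{\circ aj}(z),\,\cdot\,)$, so two of them coincide. We may assume that those with $s=0$ and $s=1$ coincide for infinitely many $j$. For these $j$, the maps
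\[
\sigma_{s,j}=P(\phi_s+\tau\lambda^{-j}),\qquad s=0,1,
\]
satisfy $A^{\circ aj}\circ\sigma_{0,j}=A^{\circ aj}\circ\sigma_{1,j}$, whence $\sigma_{0,j}^*\omega_A=\sigma_{1,j}^*\omega_A$. Both maps tend to the identity. So Theorem~\ref{lev}, applied to $\sigma_{1,j}\circ\sigma_{0,j}^{-1}$, shows that they are equal for infinitely many $j$. By the identity theorem,
\[
P(\phi_0(z_0)+t)=P(\phi_1(z_0)+t),\qquad t\in\C.
\]
Thus, $P$ is periodic, which again contradicts Lemma~\ref{tr}. \qed

\subsection{Decompositions}
We call a function $\Psi$ meromorphic on $\C$ a \emph{generalized Poincar\'e function} of $A$ if there are functions $u_n$, $n\geq0$, meromorphic on $\C$, such that
\[
u_0=\Psi,\qquad A\circ u_{n+1}=u_n,
\]
and every disc in $\C$ is mapped injectively by some $u_n$. Such functions arise from parabolic leaves of the natural extension of $A$ (see \cite{lm}). A Poincar\'e function $P$ belongs to this class, with $u_{aj}(t)=P(\lambda^{-j}t)$. Hence, the following result contains Theorem~\ref{t2}.

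\begin{theorem}\label{prime}
Let $\Psi$ be a generalized Poincar\'e function of a non-special rational function $A$. If $\Psi=p\circ h$, where $p$ is a transcendental meromorphic function and $h$ is an entire function, then $h$ is a polynomial of degree one.
\end{theorem}

\pr Let $S_n$ be the normalization of the irreducible component of the analytic curve
\[
\{(w,z)\in\C\times\C\P^1:\ p(w)=A^{\circ n}(z)\}
\]
that contains the image of $(h,u_n)$, and let $\pi_n\colon S_n\to\C$ and $p_n\colon S_n\to\C\P^1$ be the projections. The map $\pi_n$ is non-constant and proper. Thus, $S_n$ is non-compact and admits a non-constant map from $\C$, so it is isomorphic to $\C$ or $\C^*$. Being proper, the maps $\pi_n$ and the maps $S_{n+1}\to S_n$ induced by $(\id,A)$ are finite morphisms of affine algebraic curves.

Suppose that $\deg\pi_n\geq2$ for some $n$. Then the fiber product $S_n\times_\C S_n$ has a component $T_n$ other than the diagonal. For each $m\geq n$, choose a component $T_m$ of $S_m\times_\C S_m$ lying over $T_n$. The map $(p_m,p_m)$ sends $T_m$ into a component $C_m$ of the algebraic curve
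\[
A^{\circ m}(z_1)=A^{\circ m}(z_2).
\]
Since $A^{\circ m}\circ p_m=p\circ\pi_m$ and $p$ is transcendental, this map does not extend to the punctures of $T_m$. By Picard's theorem, $C_m$ has genus at most one.

The map $(A,A)^{\circ(m-n)}$ takes $C_m$ onto $C_n$, and the image of a curve of genus at most one again has genus at most one. Hence, Theorem~\ref{gen} applies to $C_n$ with $B=A$, and $C_n$ is periodic under $(A,A)$. Since its $n$th image is the diagonal, $C_n$ itself is the diagonal. This is impossible, because $(\pi_n,p_n)$ is generically injective and $T_n$ is not the diagonal.

Thus, all $\pi_n$ are isomorphisms, and
\[
u_n=p_n\circ\pi_n^{-1}\circ h,\qquad n\geq0.
\]
It follows that $h$ is injective on every disc, so $h$ has degree one. \qed

\section{Proof of Theorem \ref{t1}}
Let $\mu$, $\nu$, and $\sigma$ be as in Theorem~\ref{t1}. For the moment, $A$ and $B$ may be special. Up to a countable set, $U$ is covered by countably many discs $D\subset\C$ with the following properties: $\sigma$ maps $D$ injectively onto a domain $D'\subset\C$; $J(A)\not\subset D$ and $J(B)\not\subset D'$; and, if $A$ or $B$ is special, there is a branch $\vartheta_A$ of $\Theta_A^{-1}$ on $D$ or a branch $\vartheta_B$ of $\Theta_B^{-1}$ on $D'$, respectively.

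Since $\mu$ has no atoms, for one of these discs the measures $\sigma_*(\mu|_D)$ and $\nu$ are not mutually singular. So there is a compact set $E\subset D\cap X$ with $\mu(E)>0$ such that
\be\label{equiv}
\sigma_*(\mu|_E)\quad\text{is equivalent to}\quad\nu|_F,\qquad\text{where}\quad F=\sigma(E).
\ee
For $x\in E$ and $y=\sigma(x)$, define germs at zero by
\be\label{psiphi}
\Psi_x=\psi_x^{-1},\qquad\Phi_y(t)=\sigma\bigl(\Psi_x(t/\sigma'(x))\bigr).
\ee
Then $\Phi_y(0)=y$ and $\Phi_y'(0)=1$. Shrinking $E$, we may assume that, for some $\rho>0$, all $\Psi_x$ and $\Phi_y$ map $D(0,\rho)$ injectively into $D$ and $D'$, respectively.

We state the next two lemmas for the functions $\Phi_y$. Taking $(A,\mu,\id)$ in place of $(B,\nu,\sigma)$, we obtain the same statements for $A$ and the functions $\Psi_x$.

\begin{lemma}\label{ext}
For $\nu$-almost every $y\in F$ and every $n\geq1$ with $B^{\circ n}(y)\in F$,
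\be\label{fe}
B^{\circ n}(\Phi_y(t))=\Phi_{B^{\circ n}(y)}\bigl((B^{\circ n})'(y)\,t\bigr).
\ee
For these $y$ and $n$, the numbers $|(B^{\circ n})'(y)|$ tend to infinity with $n$, uniformly in $y$. Moreover, for $\nu$-almost every $y\in F$, the germ $\Phi_y$ extends to a generalized Poincar\'e function of $B$.
\end{lemma}

\pr Let $F_n$ be the set of $y\in F$ with $B^{\circ n}(y)\in F$, and $E_n$ its preimage in $E$. Since $\nu$ is invariant, $(B^{\circ n})_*(\nu|_{F_n})\leq\nu|_F$. By \eqref{equiv}, the map
\[
\gamma=\sigma^{-1}\circ B^{\circ n}\circ\sigma
\]
takes $\mu|_{E_n}$ to a measure absolutely continuous with respect to $\mu$. This map is defined near $E_n$ and is locally injective outside a finite set. By Theorem~\ref{lin}, it is linear at almost every point of $E_n$, and this is equivalent to \eqref{fe}.

Next, almost every point of $F$ lies in $J(B)$. Indeed, $\nu|_F$ has no atoms, so almost every point of $F$ is recurrent and non-periodic. If such a point lies in the Fatou set, it belongs to an invariant circle in a rotation domain. The restriction of $\nu$ to a rotation domain is invariant under all rotations, and so, away from the center, it vanishes on sets of dimension zero. But $\nu|_F$ is carried by such a set by Lemma~\ref{dim}.

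Suppose now that \eqref{fe} holds, $y\in J(B)$, and $|(B^{\circ n})'(y)|\leq R$, where $R\geq1$. Then $B^{\circ n}$ maps $\Phi_y(D(0,\rho/R))$ into $D'$. By Koebe's theorem, this set contains $D(y,\rho/(4R))$. However, if $n$ is large enough in terms of $R$ alone, the image of the latter disc contains $J(B)$. As $J(B)\not\subset D'$, this proves the second assertion.

Finally, by the Poincar\'e recurrence theorem for the natural extension of $\nu$, almost every $y\in F$ has a backward orbit $y_{-n}$ that visits the set where the first two assertions hold infinitely often. For the times $n$ of these visits, set
\be\label{un}
\lambda_n=(B^{\circ n})'(y_{-n}),\qquad u_n(t)=\Phi_{y_{-n}}(t/\lambda_n).
\ee
Then $u_n$ is injective on $D(0,\rho|\lambda_n|)$, where $\lambda_n\to\infty$. By \eqref{fe}, $B^{\circ n}\circ u_n=\Phi_y$ and $B^{\circ(m-n)}\circ u_m=u_n$ for any two such times $m>n$. These identities extend $\Phi_y$ and all $u_n$ to $\C$, and define $u_n$ for the remaining $n$. \qed

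\begin{lemma}\label{spe}
If $B$ is special, then $\vartheta_B\circ\Phi_y$ is affine near zero for $\nu$-almost every $y\in F$. Conversely, if there is a meromorphic function $\Phi$ on $\C$ such that, for $\nu$-almost every $y\in F$,
\be\label{aff}
\Phi_y(t)=\Phi(c_yt+t_y)\qquad\text{with some } c_y\in\C^*,\ t_y\in\C,
\ee
then $B$ is special.
\end{lemma}

\pr If $B$ is special, then the maps $\vartheta_B\circ B^{\circ n}\circ\vartheta_B^{-1}$ are locally affine wherever they are defined. Thus, in the notation \eqref{un}, the germ $\vartheta_B\circ\Phi_y$ is the composition of an affine map with $\vartheta_B\circ u_n$. The latter function is holomorphic and injective on $D(0,\rho|\lambda_n|)$. Hence, $\vartheta_B\circ\Phi_y$ extends to an injective entire function, and is affine.

Assume now that \eqref{aff} holds. Since $\Phi(t_y)=y$ and $c_y\Phi'(t_y)=1$, the numbers $t_y$ and $c_y$ can be chosen measurably, and $t_y$, $c_y$, and $c_y^{-1}$ are bounded on a set of positive measure. Take a non-periodic point $y$ of this set that satisfies the conclusions of Lemma~\ref{ext} and returns to the set infinitely often. For the return times $n$, equality \eqref{fe} becomes
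\[
B^{\circ n}\circ\Phi=\Phi\circ L_n,
\]
where $L_n$ are affine maps such that $L_n'\to\infty$ and the points $L_n(t_y)=t_{B^{\circ n}(y)}$ are bounded. Fix a return time $m$ with $|L_m'|>1$, and let $t_*$ be the fixed point of $L_m$. As $y$ is not periodic, $t_*\neq t_y$. Therefore, $L_n(t_*)\to\infty$, and for large $n$ the commutator of $L_m$ and $L_n$ is a non-trivial translation. Each $L_n$ multiplies $\Phi^*\omega_B$ by a constant, so this translation preserves $\Phi^*\omega_B$. By Lemma~\ref{tr}, applied to $\Phi(t_*+t)$, the function $B$ is special. \qed

\vskip 0.2cm
\noindent{\it Proof of Theorem~\ref{t1}.}
Suppose first that $A$ is special. By Lemma~\ref{spe}, almost all $\vartheta_A\circ\Psi_x$ are affine. So, by \eqref{psiphi}, almost every $\Phi_y$ is, near zero, the composition of the single function $\Phi=\sigma\circ\vartheta_A^{-1}$ with an affine map. By Lemma~\ref{ext}, $\Phi$ extends to a meromorphic function on $\C$. Thus, \eqref{aff} holds, and $B$ is special. In the same way, if $B$ is special, then so is $A$. Hence, under the hypothesis of the theorem, neither $A$ nor $B$ is special.

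By Lemma~\ref{ext}, for almost every $x\in E$ the map
\[
\Gamma_x(t)=\bigl(\Psi_x(t),\ \Phi_{\sigma(x)}(\sigma'(x)\,t)\bigr)
\]
is defined on $\C$, and its coordinates are generalized Poincar\'e functions of $A$ and $B$. Near zero, it takes values in the graph of $\sigma|_D$.

Let $\mathcal S$ be the Riemann surface of the complete analytic continuation of this graph (cf. \cite{in}). That is, $\mathcal S$ is the connected component containing the graph in the space of irreducible germs of analytic curves in $(\C\P^1)^2$, with charts given by normalizations. All the maps $\Gamma_x$ lift to $\mathcal S$. Thus, the universal covering of $\mathcal S$ is $\C\P^1$ or $\C$. In the first case, the graph of $\sigma$ lies on an algebraic curve. In the second case,
\[
\Gamma_x=(p_1,p_2)\circ h_x,
\]
where $h_x$ is entire, while $p_1$ and $p_2$ are meromorphic on $\C$ and do not depend on $x$. If $p_1$ or $p_2$ were transcendental, then all $h_x$ would be affine by Theorem~\ref{prime}. Since $\Psi_x=p_1\circ h_x$, Lemma~\ref{spe} would then imply that $A$ is special. Therefore, $p_1$ and $p_2$ are rational.

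In both cases, the graph of $\sigma$ and the images of the maps $\Gamma_x$ lie on an irreducible algebraic curve $C$ with non-constant projections. For all $n,m\geq0$, we can write
\[
\Gamma_x=(A^{\circ n}\circ f,\ B^{\circ m}\circ g)
\]
with $f$ and $g$ meromorphic on $\C$. The image of $(f,g)$ lies on a component of the preimage of $C$ under $(A^{\circ n},B^{\circ m})$, and by Picard's theorem this component has genus at most one. Theorem~\ref{gen} now shows that $C$ is invariant under $(A^{\circ k},B^{\circ l})$ for some $k,l\geq1$. \qed

\vskip 0.2cm
\noindent{\it Proof of Corollary~\ref{c1}.}
Apply Theorem~\ref{t1} with $\sigma=\id$. The diagonal is invariant under $(A^{\circ k},B^{\circ l})$ only if $A^{\circ k}=B^{\circ l}$. \qed

\vskip 0.2cm
\noindent{\it Proof of Corollary~\ref{c2}.}
The condition is sufficient by Theorem~\ref{t1}. Conversely, let $C$ be an irreducible curve with non-constant projections that is invariant under $(A^{\circ k},B^{\circ l})$. Let $G$ be the induced endomorphism of its normalization, and let $\pi_1,\pi_2$ be the projections. Taking a weak limit of the Ces\`aro averages of any lift of $\mu$, we obtain a $G$-invariant probability measure $\t\mu$ with $(\pi_1)_*\t\mu=\mu$. The measure
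\[
\nu=\frac1l\sum_{i=0}^{l-1}(B^{\circ i}\circ\pi_2)_*\t\mu
\]
is $B$-invariant. Since $\t\mu$ has no atoms, there is a disc $V$ with $\t\mu(V)>0$ on which $\pi_1$ is injective. Let $U=\pi_1(V)$ and $\sigma=\pi_2\circ(\pi_1|_V)^{-1}$. Then both $\sigma_*(\mu|_U)$ and $l\nu$ dominate the non-zero measure $(\pi_2)_*(\t\mu|_V)$. \qed

\smallskip

We conclude with examples showing that the hypotheses of Theorem~\ref{t1} cannot be omitted. In the first two, the degrees are $2$ and $3$, so no iterates of $A$ and $B$ are intertwined.

\begin{example}\label{ex1}
Both maps \eqref{bl} are Blaschke products fixing zero, and hence preserve the Lebesgue measure on the unit circle. For $c\neq0$, the second map is non-special, since it has a fixed critical point that is not totally ramified. Thus, the condition $h_\mu(A)=0$ is needed.
\end{example}

\begin{example}\label{ex2}
Let $A=\lambda z+z^2$ and $B=\lambda z+z^3$, where $\lambda=e^{2\pi i\alpha}$ and $\alpha$ is Diophantine. The two maps are holomorphically conjugate near zero. The conjugacy takes the invariant measure on a small invariant circle of $A$, which is non-atomic and has zero entropy, to a $B$-invariant measure. Thus, the condition $\chi>0$ is needed.
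\end{example}

\begin{example}\label{ex3}
Let $\wp$ be a Weierstrass function with period $1$, and let $B$ be the Latt\`es map defined by $B(\wp(t))=\wp(2t)$. The transcendental function $\sigma$ defined on $\C^*$ by
\[
\sigma(e^{2\pi it})=\wp(t)
\]
satisfies $\sigma\circ z^2=B\circ\sigma$, so it takes every measure in $\mathcal Z(z^2)$ to a $B$-invariant measure. Thus, the theorem fails if both functions are special.
\end{example}

\begin{thebibliography}{99}

\bibitem{do} N. Dobbs, {\it Measures with positive Lyapunov exponent and conformal measures in rational dynamics}, Trans. Amer. Math. Soc. 364 (2012), 2803--2824.

\bibitem{dfg} R. Dujardin, C. Favre, T. Gauthier, {\it When do two rational functions have locally biholomorphic Julia sets?}, Trans. Amer. Math. Soc. 376 (2023), 1601--1624.

\bibitem{fg} C. Favre, T. Gauthier, {\it The arithmetic of polynomial dynamical pairs}, Ann. of Math. Stud. 214, Princeton Univ. Press, 2022.

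\bibitem{fu} H. Furstenberg, {\it Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory 1 (1967), 1--49.

\bibitem{h1} M. Hochman, {\it Geometric rigidity of $\times m$ invariant measures}, J. Eur. Math. Soc. 14 (2012), 1539--1563.

\bibitem{h2} M. Hochman, {\it Smooth symmetries of $\times a$-invariant sets}, J. Mod. Dyn. 13 (2018), 187--197.

\bibitem{h3} M. Hochman, {\it Dense times-$b$ orbits from times-$a$ invariant sets and measures, in zero entropy}, arXiv:2609.21481.

\bibitem{in} H. Inou, {\it Extending local analytic conjugacies}, Trans. Amer. Math. Soc. 363 (2011), 331--343.

\bibitem{jx} Z. Ji, J. Xie, {\it Local rigidity of Julia sets}, arXiv:2302.02562.

\bibitem{jo} A. Johnson, {\it Measures on the circle invariant under multiplication by a nonlacunary subsemigroup of the integers}, Israel J. Math. 77 (1992), 211--240.

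\bibitem{le} G. Levin, {\it Symmetries on the Julia set}, Math. Notes 48 (1990), 1126--1131.

\bibitem{lp} G. Levin, F. Przytycki, {\it When do two rational functions have the same Julia set?}, Proc. Amer. Math. Soc. 125 (1997), 2179--2190.

\bibitem{lm} M. Lyubich, Y. Minsky, {\it Laminations in holomorphic dynamics}, J. Differential Geom. 47 (1997), 17--94.

\bibitem{ma} R. Ma\~n\'e, {\it The Hausdorff dimension of invariant probabilities of rational maps}, in: Dynamical Systems, Valparaiso 1986, Lecture Notes in Math. 1331, Springer, 1988, 86--117.

\bibitem{ms} A. Medvedev, T. Scanlon, {\it Invariant varieties for polynomial dynamical systems}, Ann. of Math. (2) 179 (2014), 81--177.

\bibitem{mi} J. Milnor, {\it On Latt\`es maps}, in: Dynamics on the Riemann sphere, Eur. Math. Soc., 2006, 9--43.

\bibitem{gen} F. Pakovich, {\it Algebraic curves $A^{\circ l}(x)-U(y)=0$ and arithmetic of orbits of rational functions}, Mosc. Math. J. 20 (2020), 153--183.

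\bibitem{ic} F. Pakovich, {\it Invariant curves for endomorphisms of $\P^1\times\P^1$}, Math. Ann. 385 (2023), 259--307.

\bibitem{int} F. Pakovich, {\it On intertwined polynomials}, arXiv:2510.01877.

\bibitem{orb} F. Pakovich, {\it On intersections of orbits of rational functions}, arXiv:2612.39473.

\bibitem{pu} F. Przytycki, M. Urba\'nski, {\it Conformal fractals: ergodic theory methods}, London Math. Soc. Lecture Note Ser. 371, Cambridge Univ. Press, 2010.

\bibitem{ru} D. Rudolph, {\it $\times2$ and $\times3$ invariant measures and entropy}, Ergodic Theory Dynam. Systems 10 (1990), 395--406.

\bibitem{wa} P. Walters, {\it An introduction to ergodic theory}, Grad. Texts in Math. 79, Springer, 1982.

\bibitem{circ} {\it Common invariant measures and minimality for circle maps}, preprint, arXiv:2612.26904.

\end{thebibliography}

\end{document}
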